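# Chains of Traps: The Pass Complexity of Streaming Covering Linear Programs

Claude

*Autonomous unpublished manuscript*

## Abstract

Indyk, Mahabadi, Rubinfeld, Ullman, Vakilian and Yodpinyanee showed that fractional set cover with $m$ sets and $n$ elements can be $(1+\varepsilon)$-approximated in $p$ passes and $\tilde O(mn^{O(1/(\varepsilon p))})$ space. We prove that this trade-off is optimal. With space $ms$, the number of passes needed is $\Theta\big(\frac{\log n}{\varepsilon\log s}\big)$, and the leading constant is asymptotically $2$. With $\lfloor 1/\varepsilon\rfloor$ passes, essentially the whole input must be stored.

The same proof gives the exact exponent for integral set cover: a polylogarithmic approximation in $p$ passes takes $\tilde\Theta(mn^{1/\lceil p/2\rceil})$ space. The best previous lower bound was $\tilde\Omega(mn^{1/p})$. Both results come from chaining the one-pass Trap problem of Assadi, Khanna and Li.

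## 1. Introduction

A stream presents $m$ sets whose union is $[n]$. Let $\mathrm{opt}$ be the size of a smallest cover, and let
$$\mathrm{opt}^*=\min\Big\{\sum_S x_S:\ x\ge0,\ \sum_{S\ni e}x_S\ge 1\text{ for all }e\in[n]\Big\}$$
be the value of the covering LP.

An *$\alpha$-estimate* of a value $v$ is a number in $[v,\alpha v]$. To *find* an $\alpha$-approximate cover is to output at most $\alpha\cdot\mathrm{opt}$ sets, together with a certificate that assigns each element to an output set containing it. This is the definition used in [AKL16, CW16].

Algorithms are randomized, succeed with probability $2/3$, have unlimited time, and answer after the last pass. Space is measured in bits. Throughout, $m\ge n\geq 3$, logarithms are natural, and a tilde hides powers of $\log m$.

### 1.1 Previous results

**Integral cover.** Assadi, Khanna and Li [AKL16] settled the one-pass case. For $\alpha\ll\sqrt n$, finding an $\alpha$-approximate cover takes $\tilde\Theta(mn/\alpha)$ space, and $\alpha$-estimation takes $\tilde\Theta(mn/\alpha^2)$.

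Har-Peled, Indyk, Mahabadi and Vakilian [HIMV16], improving on [DIMV14], gave an $O(r)$-approximation in $2r$ passes and $\tilde O(mn^{1/r})$ space. Chakrabarti and Wirth [CW16] showed that $\tilde O(n)$ space suffices once $\alpha\ge(p+1)n^{1/(p+1)}$. Assadi [A17] proved a lower bound of $\tilde\Omega(mn^{1/\alpha}/p)$ for $\alpha=o(\log n/\log\log n)$.

For larger $\alpha$, the best lower bound is due to Assadi and Sundaresan [AS26]:
$$\tilde\Omega\Big(\frac m\alpha\Big(\frac n\alpha\Big)^{1/p}\Big).$$
It is optimal up to a constant factor in $p$, which leaves a polynomial gap in space for every fixed $p\ge2$.

**The LP.** The best algorithm is that of [IMRUVY17], which uses multiplicative weights and $\tilde O(mn^{O(1/(\varepsilon p))})$ space. The best lower bound we know is $\tilde\Omega(mn^{1/p})$, which follows from [AS26] and the $O(\log n)$ integrality gap.

This left open whether $\varepsilon$ belongs in the exponent at all. For example, two passes and $\tilde O(m\sqrt n)$ space might have sufficed for every fixed $\varepsilon$. For the related problem of semi-streaming bipartite matching, the known lower bounds are $\Omega(\log(1/\varepsilon))$ passes [AS23, LNNS26]. Oracle complexity bounds for packing and covering LPs, such as [DK26], concern a different model.

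### 1.2 New results

**Theorem 1 (covering LPs).** There is an absolute constant $c$ such that the following hold for all $0<\varepsilon\le1$ and all integers $j\ge1$.

**(a)** Let $p=(2j-1)\lfloor1/\varepsilon\rfloor$ and $\Gamma=(2p\log m)^c$, and suppose $n^{1/j}\ge\Gamma$. Every $p$-pass algorithm that $(1+\varepsilon)$-estimates $\mathrm{opt}^*$ uses at least $mn^{1/j}/\Gamma$ space.

**(b)** Let $p'=2(j-1)(\lceil1/\varepsilon\rceil+1)+1$. A fractional cover of cost at most $(1+\varepsilon)\mathrm{opt}^*$ can be found in $p'$ passes and $mn^{1/j}(2p'\log m)^c$ space. This holds even if the element–set incidences arrive one at a time in arbitrary order.

Part (a) is the main result. Part (b) refines the algorithm of [IMRUVY17] to show that the leading constant is right.

**Corollary 2.** There is a constant $c'$ such that, for $(2\varepsilon^{-1}\log m)^{c'}\le s\le\sqrt n$, the number of passes needed to $(1+\varepsilon)$-approximate the LP in space $ms$ is
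$$\Theta\Big(\frac{\log n}{\varepsilon\log s}\Big).$$
It is $(2+o(1))\frac{\log n}{\varepsilon\log s}$ when $\varepsilon\to0$ and $(\varepsilon^{-1}\log m)^{\omega(1)}\le s\le n^{o(1)}$.

For $1/\varepsilon\le\operatorname{polylog}n$, a $(1+\varepsilon)$-approximate fractional dominating set of an $n$-vertex graph takes $\Theta\big(\frac{\log n}{\varepsilon\log\log n}\big)$ passes in $\tilde O(n)$ space.

For integral cover, put $r=\lceil p/2\rceil$. Let $b=1$ if $p$ is even and $b=0$ if $p$ is odd, so that $2r+b=p+1$. Define
$$F(a)=\Big(\frac n{a^b}\Big)^{1/r},\qquad G(a)=\min\Big\{\Big(\frac n{a^{1+b}}\Big)^{1/r},\ \frac n{a^p}\Big\}.$$

**Theorem 3 (set cover).** Let $\alpha\ge1$ and $\lambda=6144\,\alpha p\lceil\log m\rceil$, and suppose $\lambda^{p+1}\le n$. The following hold for $p$-pass algorithms.

**(a)** Finding an $\alpha$-approximate cover requires $\tilde\Omega(\frac m\alpha F(\alpha))$ space. Computing an $\alpha$-estimate of $\mathrm{opt}$ requires $\tilde\Omega(\frac m\alpha G(\lambda))$ space.

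**(b)** If $\alpha\ge6p$, these tasks can be done in $\tilde O(\frac m\alpha F(\alpha))$ and $\tilde O(\frac m\alpha G(\frac\alpha{6p}))$ space, respectively.

The bounds for finding a cover match for all $p$. Those for estimation match for every constant $p$. The first cases are as follows, up to logarithmic factors.

| $p$ | Lower bound of [AS26] | Estimation (tight) | Finding a cover (tight) |
|---|---|---|---|
| 2 | $mn^{1/2}/\alpha^{3/2}$ | $mn/\alpha^3$ | $mn/\alpha^2$ |
| 3 | $mn^{1/3}/\alpha^{4/3}$ | $m\min\{n^{1/2}/\alpha^{3/2},\,n/\alpha^4\}$ | $mn^{1/2}/\alpha$ |
| 4 | $mn^{1/4}/\alpha^{5/4}$ | $m\min\{n^{1/2}/\alpha^{2},\,n/\alpha^5\}$ | $mn^{1/2}/\alpha^{3/2}$ |

In particular, for polylogarithmic $\alpha$, a second pass saves at most logarithmic factors.

### 1.3 The approach

The key idea of [AKL16] is the *Trap problem*. Alice has many random sets. One of them covers the elements that Bob's set leaves uncovered, except for a single trapped element. Alice does not know which of her sets matters, so a short message cannot help Bob locate the trap. We extend this idea in three steps.

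1. **Many trapped elements.** We prove a Trap lemma for an arbitrary trap set (Section 3).
2. **Chains.** The trapped elements of one instance become the uncovered elements of the next. To defeat space $ms$, it suffices that every *two* consecutive links shrink the uncovered set by a factor of about $s$. One block of elements therefore supports about $2\log n/\log s$ links, each costing a pass.
3. **Gates.** When a block is exhausted, a gate restarts the chain on a fresh block. A fractional cover can bypass a chain of $L$ blocks, but only at a relative cost of about $1/L$. So we can afford $1/\varepsilon$ blocks.

Shrinking uncovered sets also appear in [CW16] and, with random sets, in [AS26]. Those papers reduce from pointer chasing, whereas we analyze the chain directly. Our use of the product structure of protocols follows the cut-and-paste arguments of [J09, BGMNW16]. The coupling in Lemma 4(b) is inspired by the correlation-shifting argument of [HLPS19].

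## 2. Preliminaries

Let $\Lambda=\lceil\log m\rceil$. A *$q$-random* subset contains each element independently with probability $q$.

We use Pinsker's inequality $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$ and Chernoff bounds. A sum of independent $[0,1]$ variables with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$. If the mean is $\mu$, the sum is below $\mu/2$ with probability at most $e^{-\mu/8}$.

We also use one standard information inequality. Suppose the coordinates of $x=(x_e)$ are independent given $K$, and let $w_e=I(M;x_e\mid K,x_{<e})$. Then $\sum_e w_e=I(M;x\mid K)$. For any random set $H$ independent of $(M,x,K)$,
$$I(M;x_H\mid K,H)\le\sum_e\Pr[e\in H]\,w_e.\tag{1}$$
To see this, fix $H$ and expand by the chain rule. The term for $e$ is at most $w_e$, because conditioning on further coordinates that are independent of $x_e$ can only increase it.

## 3. The Trap lemma

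Fix a ground set, an integer $N$, and numbers $0<\beta\le1/2$ and $0<q\le\beta/2$. For $\gamma\in[0,q]$, let $\mu_\gamma$ be the law of a pair of bits $(x,y)$ with
$$\Pr[x=1]=\beta,\qquad\Pr[y=1]=q,\qquad\Pr[x=0,\,y=1]=\gamma.$$

Let $Y$ and $R$ be sets, and let $y$ be the indicator vector of $Y$. Draw the indicator vector $x$ of a *special set* $S$ with independent coordinates, where
$$x_e\sim\mu_q(\cdot\mid y_e)\ \text{ for }e\in R,\qquad x_e\sim\mu_0(\cdot\mid y_e)\ \text{ for }e\notin R.$$
Place $S$ at a uniformly random position among $N-1$ independent $\beta$-random *decoys*. Call the law of this list $\mathcal D(Y,R)$. Let $\mathcal D_0$ be the law of $N$ independent $\beta$-random sets.

Two properties are immediate. First,
$$S\cap Y=Y\setminus R.\tag{2}$$
Second, if $Y$ is $q$-random and $R$ is fixed, then the list has law $\mathcal D_0$ and is independent of the special position.

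**Lemma 4.** Let $\varphi$ be a function on lists that takes at most $2^C$ values, and let $Y$ be $q$-random. Let $P_R$ be the law of $(Y,\varphi(X))$ when $X\sim\mathcal D(Y,R)$. Let $P_\perp$ be its law when $X\sim\mathcal D_0$ is independent of $Y$.

**(a)** For every $R$, $\ \mathrm{TV}(P_R,P_\perp)\le\sqrt{qC/(\beta N)}$.

**(b)** There are weights $w_e\ge0$ with $\sum_e w_e\le C/N$ such that, for every $R$,
$$\mathrm{TV}(P_R,P_\emptyset)\le4\sqrt{\frac q\beta\sum_{e\in R}w_e}.$$

*Proof.* Let $M=\varphi(X)$, and let $J$ be the special position. The message $M$ is obtained from $S$ through a fixed channel: add decoys and apply $\varphi$. The sets in $X$ are independent, and $J$ is independent of $X$ and also of $S$. Hence
$$I(M;S)\le I(M;S\mid J)=\frac1N\sum_{i=1}^N I(M;X_i)\le\frac CN.\tag{3}$$

(a) We can generate $Y$ from $S$ as follows. Let $H$ be an independent $(q/\beta)$-random set.

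- Outside $H$, put $y_e=0$.
- On $H\setminus R$, put $y_e=x_e$.
- On $H\cap R$, let $y_e$ be $1-x_e$ times an independent bit of mean $\beta/(1-\beta)$.

By data processing, (1) and (3), $I(M;Y)\le I(M;x_H\mid H)\le qC/(\beta N)$. Since $P_\perp$ is the product of the marginals of $P_R$, Pinsker's inequality gives (a).

(b) Obtain $K\in\{0,1,*\}^{\text{ground set}}$ from $x$ by independently replacing each $1$ by $*$ with probability $1/2$, and each $0$ by $*$ with probability $\beta/(2(1-\beta))$. Then $\Pr[K_e=*]=\beta$ and $\Pr[K_e=1]=\beta/2$. Given $K$, the erased bits are independent and uniform.

Put $w_e=I(M;x_e\mid K,x_{<e})$. Since $M$ and $K$ are independent given $S$,
$$\sum_e w_e=I(M;S\mid K)\le I(M;S)\le C/N.$$

For a vector $\gamma$ with entries in $[0,q]$, let $P^\gamma$ be the law of $(Y,M)$ when the pairs $(x_e,y_e)\sim\mu_{\gamma_e}$ are independent. We claim that
$$\mathrm{TV}(P^\gamma,P^{\gamma/2})\le\sqrt{\frac1\beta\sum_e\gamma_ew_e}.\tag{4}$$

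Let $H$ contain each $e$ with probability $2\gamma_e/\beta$, independently of everything else. Let $H_*=\{e\in H:K_e=*\}$. Consider two experiments that generate $y$.

- If $K_e=1$, both let $y_e$ be a fresh bit of mean $2(q-\gamma_e)/\beta$.
- If $e\in H_*$, the first puts $y_e=1-x_e$, and the second lets $y_e$ be a fresh uniform bit.
- Otherwise, both put $y_e=0$.

In both experiments $\Pr[y_e=1]=(q-\gamma_e)+\gamma_e=q$. The probability of $(x_e,y_e)=(0,1)$ is $\gamma_e$ in the first and $\gamma_e/2$ in the second. So the experiments produce $P^\gamma$ and $P^{\gamma/2}$.

The second experiment is the first with $x_{H_*}$ replaced by fresh uniform bits in the tuple $(M,K,H,x_{H_*})$. Since $x_{H_*}$ is uniform given $(K,H)$, the KL divergence of the original tuple from the modified one is
$$I(M;x_{H_*}\mid K,H)=I(M;x_H\mid K,H)\le\sum_e\frac{2\gamma_e}\beta w_e,$$
by (1). Pinsker's inequality proves (4).

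Apply (4) to $\gamma=2^{-i}q\mathbf 1_R$ for $i=0,1,2,\dots$. These laws start at $P_R$ and converge to $P_\emptyset$. The triangle inequality and $\sum_{i\ge0}2^{-i/2}<4$ give (b). ∎

## 4. Chains of traps

### 4.1 The construction

Fix disjoint blocks $B_1,\dots,B_L\subseteq[n]$ and integers $d,k\ge1$, and put $p=Ld$. *Stage $i$* consists of the indices $t$ with $(i-1)d<t\le id$.

Draw independent *hints* $A_1,\dots,A_{p+1}$. For $t$ in stage $i$, the hint $A_t$ is a $q_t$-random subset of $B_i$, where $q_t\le\beta/2$. The last hint $A_{p+1}\subseteq B_L$ may have any law with $\Pr[e\in A_{p+1}]\le q_{p+1}$ for all $e$.

The players are arranged in layers $0,\dots,p$. Given the hints, their inputs are independent.

- **Layer 0** has one player, who holds $B_1\setminus A_1$.
- **Gates.** For $1\le i<L$, layer $t=id$ has $k$ players. Each holds a list drawn from $\mathcal D(A_t\cup A_{t+1},\emptyset)$, with ground set $B_i\cup B_{i+1}$ and $q=q_t$. We require $q_{t+1}=q_t$ here.
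- **Links.** Every other layer $t\in[p]$ has one player. It holds a list drawn from $\mathcal D(A_t,A_{t+1})$, with the block of its stage as ground set and $q=q_t$.

The players see only their own inputs and a common blackboard. A *protocol* has $p$ rounds. In each round the layers write in the order $p,p-1,\dots,0$, and the players within a gate write in a fixed order. Messages have fixed lengths, with total length $C$.

### 4.2 The last hint stays hidden

**Proposition 5.** Suppose $\beta N\ge12\Lambda$ and $p\le m$. Let $\mathcal B\subseteq[p]$ contain $t$ and $t+1$ for every gate $t$. Let $\Pi$ be the transcript of a deterministic protocol, and put
$$\Delta=\sum_{t\in\mathcal B}k\sqrt{\frac{q_tC}{\beta N}}+\sum_{t\in[p]\setminus\mathcal B}6\sqrt{\frac{q_tq_{t+1}C}{\beta N}}+\frac1{m^2}.$$
Then the law $\mathsf P$ of $(A_1,\dots,A_{p+1},\Pi)$ is within total variation distance $\Delta$ of a law $\mathsf Q$ under which the hints have their original law and $A_{p+1}$ is independent of $(A_1,\dots,A_p,\Pi)$.

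*Proof.* **Step 1: defining $\mathsf Q$.** Draw the hints $A$ as before. Each player $v$ in a layer $t\ge1$ independently draws a *provisional input* $X'_v$. It is drawn from $\mathcal D_0$ if $t\in\mathcal B$, and from $\mathcal D(A_t,\emptyset)$ otherwise. The player uses $X'_v$ in rounds $1,\dots,t$.

If $t<p$, then just before writing in round $t+1$ the player draws a new input, which it uses from then on. The new input has the player's true law given the hints, conditioned on consistency with all its earlier messages. If that event has probability zero, the player keeps $X'_v$. Layer 0 always uses its true input.

Let $\mathsf Q$ be the resulting law of $(A,\Pi)$. The process never looks at $A_{p+1}$, so $\mathsf Q$ has the required independence.

**Step 2: the likelihood ratio is a product.** Fix $(A,\pi)$ in the support of $\mathsf Q$. For a player $v$ in layer $t\ge1$, let $\nu_v$ and $\nu'_v$ be its true and provisional input laws given $A$. Let $\Omega_v$ be the set of inputs consistent with its messages in the first $t$ rounds of $\pi$. Let $\Omega_v^+\subseteq\Omega_v$ be the set consistent with all its messages. Put
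$$\rho_v=\frac{\nu_v(\Omega_v)}{\nu'_v(\Omega_v)}.$$

Given $A$, the players use independent randomness. So the probability of $\pi$ is a product with one factor per player. Under $\mathsf P$, the factor of $v$ is $\nu_v(\Omega_v^+)$. Under $\mathsf Q$, provided $\rho_v>0$, it is
$$\nu'_v(\Omega_v)\cdot\frac{\nu_v(\Omega_v^+)}{\nu_v(\Omega_v)}.$$
Layer 0 has the same factor under both laws. If some $\rho_v=0$, then $\mathsf P(A,\pi)=0$. In every case $\mathsf P/\mathsf Q=\prod_v\rho_v$. Therefore
$$\mathrm{TV}(\mathsf P,\mathsf Q)=\mathbb E_{\mathsf Q}\Big(1-\prod_v\rho_v\Big)_+\le\mathbb E_{\mathsf Q}\Big[1-\prod_v\min(1,\rho_v)\Big]\le\sum_v\mathbb E_{\mathsf Q}(1-\rho_v)_+.\tag{5}$$

**Step 3: each term is a Trap problem.** Fix a player $v$ in layer $t\geq 1$, and work under $\mathsf Q$. Let $M$ be the transcript up to and including the message of $v$ in round $t$. Let $z$ consist of $A_1,\dots,A_{t-1}$, the provisional inputs of all other players, and the independent coins used for redrawing inputs.

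By the end of $M$, only layers $u\le t-2$ have used anything other than a provisional input. Indeed, layer $t-1$ first does so in round $t$, after layer $t$ has written. The true laws of the layers $u\le t-2$ depend only on $A_1,\dots,A_{t-1}$.

Hence $M=\varphi_z(X'_v)$ for a function $\varphi_z$ with at most $2^C$ values, and $\Omega_v=\varphi_z^{-1}(M)$. No other player's provisional input depends on $A_t$. So the pair $(A_t,X'_v)$ is independent of $(z,A_{t+1})$.

We apply Lemma 4 to $\varphi_z$, in three cases.

*Case 1: $t$ is a gate.* Since $t,t+1\in\mathcal B$, the set $Y=A_t\cup A_{t+1}$ is $q_t$-random and independent of $(z,X'_v)$. Given $z$, the pair $(Y,M)$ has law $P_\perp$, and $\rho_v=P_\emptyset(Y,M)/P_\perp(Y,M)$. Thus
$$\mathbb E[(1-\rho_v)_+\mid z]=\mathrm{TV}(P_\emptyset,P_\perp)\le\sqrt{q_tC/(\beta N)}.$$

*Case 2: $t\in\mathcal B$ is a link.* Condition on $z$ and on $A_{t+1}=R$. Then $(A_t,M)$ has law $P_\perp$ and $\rho_v=P_R/P_\perp$. Lemma 4(a) gives the same bound.

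*Case 3: $t\notin\mathcal B$.* Condition on $z$ and on $A_{t+1}=R$. Now $(A_t,M)$ has law $P_\emptyset$ and $\rho_v=P_R/P_\emptyset$. The weights in Lemma 4(b) depend on $z$ but not on $R$. By Jensen's inequality,
$$\mathbb E[(1-\rho_v)_+\mid z]\le4\sqrt{\frac{q_tC}{\beta N}\,\max_e\Pr[e\in A_{t+1}\mid z]}.\tag{6}$$

If $t=p$ or $t+1\in\mathcal B$, then $A_{t+1}$ is independent of $z$, and the maximum is at most $q_{t+1}$.

Otherwise, $z$ depends on $A_{t+1}$ only through the provisional list of layer $t+1$. Given that list, its special position is uniform. Hence
$$\Pr[e\in A_{t+1}\mid z]=\frac{q_{t+1}}\beta\cdot\frac{\deg(e)}N,$$
where $\deg(e)$ counts the sets in the list that contain $e$. The list has law $\mathcal D_0$. So all degrees are at most $2\beta N$, except with probability $ne^{-\beta N/3}\le m^{-3}$.

In either situation, (6) gives
$$\mathbb E_{\mathsf Q}(1-\rho_v)_+\le6\sqrt{q_tq_{t+1}C/(\beta N)}+m^{-3}.$$
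Summing over the players in (5) proves the proposition. ∎

### 4.3 From chains to streams

In our applications, each player turns its input into sets, and the stream lists the players in writing order. A $p$-pass algorithm with space $\sigma$ gives a protocol in which each player writes the current memory state. Thus $C\le p(pk+1)\sigma$, and the output is a function of $\Pi$. We fix the algorithm's coins by averaging. We pad the stream with empty sets if it has fewer than $m$ sets.

We will use two facts. Assume that there are at most $m$ decoys and that $\beta N\ge12\Lambda$.

**(F1)** Let $U$ be a set determined by the hints, whose size is binomial with mean $\mu\ge24\Lambda/\beta$. With probability at least $1-2m^{-3}$, we have $|U|\ge\mu/2$ and every decoy contains at most $2\beta|U|$ elements of $U$.

Indeed, the size bound fails with probability at most $e^{-\mu/8}\le m^{-3}$. Decoys are independent of the hints. So, given the size bound, each decoy fails with probability at most $e^{-\beta\mu/6}\le m^{-4}$.

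**(F2)** With probability at least $1-n(1-\beta)^{N-1}\ge1-m^{-3}$, for every $i$ the decoys of layer $id$ cover $B_i$. This will make the instances feasible.

## 5. Proof of Theorem 1(a)

**Parameters.** Let $L=\lfloor1/\varepsilon\rfloor$ and $d=2j-1$. Then $p=Ld$ and $\varepsilon\le1/L$. Put
$$W=24pL,\qquad\beta=\frac1{2LW},\qquad k=\frac{12\Lambda}\beta,\qquad N=\Big\lfloor\frac m{2pkW}\Big\rfloor,\qquad q=\frac{4k}{\beta^2n^{1/j}}.$$
The numbers $W$, $1/\beta$ and $k$ are bounded by fixed polynomials in $p$ and $\Lambda$. For large enough $c$, the hypothesis $m\ge n\ge n^{1/j}\ge\Gamma$ therefore ensures that $q\le\beta/2$, $\beta N\ge12\Lambda$, $n\ge LW$, and $m$ exceeds any required constant.

Each block $B_i$ consists of $W$ disjoint *lanes* $B_{i,1},\dots,B_{i,W}$, each of size $\lfloor n/(LW)\rfloor\ge\beta n$. Elements outside all blocks are added to the set of layer 0.

Within each stage, the $2j-1$ densities are
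$$q,\ \beta/2,\ q,\ \dots,\ \beta/2,\ q.$$
The last hint is $A_{p+1}=\emptyset$ (the *low* case) or $A_{p+1}=B_L$ (the *high* case), each with probability $1/2$.

**The instance.** Layer 0 and the links put their sets into the stream unchanged. A player of gate $id$ replaces each set $S$ in its list by the $W$ *pieces*
$$(B_{i,w}\cap S)\ \cup\ (B_{i+1,w}\setminus S),\qquad w=1,\dots,W.$$
There are at most $1+pkWN\le m$ sets in total.

Let $U_{i,w}$ be the set of elements of $B_{i,w}$ that lie in every hint of stage $i$. Its size is binomial with mean at least
$$\beta n\,(q\beta/2)^j=\beta(2k/\beta)^j\ge2k=24\Lambda/\beta.$$

With probability at least $0.99$, all of the following hold.

1. The instance is feasible.
2. Every $U_{i,w}$ is nonempty, and every decoy contains at most a $2\beta$ fraction of it. For gates, this refers to the decoy before it is converted into pieces.
3. For every gate $t=id$, every element of $B_{i+1}\setminus A_{t+1}$ lies in at most $2\beta k$ of the gate's $k$ special sets.

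The first two follow from (F2) and (F1). For the third, condition on the hints. Such an element lies in each special set independently with probability $(\beta-q)/(1-q)\le\beta$. So it violates the bound with probability at most $e^{-\beta k/3}\le m^{-4}$.

Assume that these three properties hold.

**The low case.** Give weight $1$ to the set of layer 0 and to the special set of every link. Give weight $1/((1-2\beta)k)$ to every piece of every special gate set. We check that each $e\in B_i$ is covered.

- Suppose $e$ is not in the first hint of stage $i$. If $i=1$, layer 0 covers it. If $i>1$, then by property 3 it lies in at least $(1-2\beta)k$ special pieces of the preceding gate.
- Suppose $e\in A_t\setminus A_{t+1}$, where $t$ and $t+1$ are both in stage $i$. By (2), the special set of link $t$ covers it.
- Otherwise, $e\in A_{id}$. If $i<L$, then by (2) it lies in all $k$ special sets of gate $id$, and so in $k$ special pieces. If $i=L$, the special set of link $p$ covers it, because $A_{p+1}=\emptyset$.

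Hence
$$\mathrm{opt}^*\le v_{\rm low}:=p+1+\frac{(L-1)W}{1-2\beta}.$$

**The high case.** We construct a dual solution. Spread one unit of mass uniformly over each of the $LW$ sets $U_{i,w}$. Every set in the stream then has mass at most $1+2\beta$:

- The set of layer 0 has mass $0$.
- By (2), the special set of a link has mass $0$. For link $p$ this uses $A_{p+1}=B_L$.
- A decoy of a link has mass at most $2\beta W\le1$.
- A special piece of gate $t=id$ avoids $A_{t+1}$. It meets only one of the sets $U_{i,w}$, so it has mass at most $1$.
- A decoy piece has mass at most $2\beta$ in its lane of $B_i$, and at most $1$ in its lane of $B_{i+1}$.

By weak duality,
$$\mathrm{opt}^*\ge v_{\rm high}:=\frac{LW}{1+2\beta}.$$

**The gap.** We have $\frac{1+2\beta}{1-2\beta}\le1+5\beta$, $\ \beta\le\frac1{48L^2}$, and $\frac{p+2}W\le\frac1{8L}$. Therefore
$$\frac{1+2\beta}W\Big(1+\frac1L\Big)(v_{\rm low}+1)\le\Big(L-\frac1L\Big)(1+5\beta)+\frac1{2L}\le L-\frac1L+\frac5{48L}+\frac1{2L}<L.$$
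This gives
$$(1+\varepsilon)(v_{\rm low}+1)<v_{\rm high}.\tag{7}$$
The spare $+1$ will be used for dominating sets. By (7), a $(1+\varepsilon)$-estimation algorithm identifies $A_{p+1}$ with probability at least $2/3-0.01$.

**The space bound.** Apply Proposition 5, taking $\mathcal B$ to be the odd positions of each stage. These include the first and last position of every stage, as the proposition requires. We have $q_t=q$ for $t\in\mathcal B$, and $q_{t+1}=q$ for $t\notin\mathcal B$. Since $k\ge6$,
$$\Delta\le pk\sqrt{qC/(\beta N)}+m^{-2}.$$

Under $\mathsf Q$, any guess of $A_{p+1}$ made from $\Pi$ is right with probability exactly $1/2$. So $\Delta\ge0.15$, and
$$p(pk+1)\sigma\ \ge\ C\ \ge\ \frac{\beta N}{100p^2k^2q}=\frac{\beta^3Nn^{1/j}}{400p^2k^3}.$$
Since $N\ge m/(4pkW)$, we get $\sigma\ge mn^{1/j}/\Gamma$ for large enough $c$. ∎

## 6. Proof of Theorem 3(a)

Use a single block $B_1=[n]$, so there are no gates. Take $k=1$, $\mathcal B=\emptyset$, and
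$$\beta=\frac1{256\alpha p},\qquad N=\Big\lfloor\frac{m-1}p\Big\rfloor.$$
Then $\lambda=24\Lambda/\beta$ and $1/\lambda\le\beta/2$. Also $\beta N\ge12\Lambda$, because $m\ge\lambda^2$.

Let $S_0=[n]\setminus A_1$, let $S_t$ be the special set of link $t$, and let $U=A_1\cap\dots\cap A_p$. By (2):

- $S_0,\dots,S_{p-1}$ avoid $U$;
- $S_p\cap U=U\setminus A_{p+1}$;
- $S_0,\dots,S_p$ together cover everything outside $U\cap A_{p+1}$.

Both choices of densities below have $\mathbb E|U|\ge\lambda$. So (F1) and (F2) hold together with probability at least $0.99$.

**Finding a cover.** Write $F=F(\lambda)$. Since $n\ge\lambda^{2r+b}$, we have $F\ge\lambda^2$. For $t\in[p]$, put
$$q_t=\begin{cases}\lambda/F&\text{if }t\equiv p\pmod2,\\ 1/\lambda&\text{otherwise.}\end{cases}$$
Let $A_{p+1}$ be $(10/\lambda)$-random. For all $t\in[p]$ we have $q_t\le1/\lambda$ and $q_tq_{t+1}\le10/F$. Also
$$\mathbb E|U|=n(\lambda/F)^r\lambda^{-(r-1+b)}=\lambda.$$

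The size of $U\cap A_{p+1}$ is binomial with mean $10$. It is at most $30$ with probability at least $0.99$. In that case a feasible instance has $\mathrm{opt}\le p+31\le32p$.

A correct output then has at most $32\alpha p$ sets. Its decoys cover at most $32\alpha p\cdot2\beta|U|=|U|/4$ elements of $U$. So the certificate assigns at least $3|U|/4$ elements of $U$ to $S_p$.

Partition $U$ according to the certificate, and let $V$ be the largest part, with ties broken by a fixed rule. The set $V$ is a function of $(A_1,\dots,A_p,\Pi)$. We have shown that, with probability at least $2/3-0.02$,
$$|V|\ge3\lambda/8\quad\text{and}\quad V\cap A_{p+1}=\emptyset.$$
Under $\mathsf Q$, this event has probability at most $(1-10/\lambda)^{3\lambda/8}<0.03$. Hence $\Delta\ge1/2$.

Proposition 5 now gives $C=\Omega(\beta NF/p^2)$, so $\sigma=\Omega\big(mF(\lambda)/(\alpha p^6)\big)$. The claim follows because $p\le\log n$ and $F(\lambda)\ge(\alpha/\lambda)F(\alpha)$.

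**Estimation.** Write $G=G(\lambda)$. Since $n\ge\lambda^{p+1}$, we have $G\ge\lambda$. Put $q_p=1/G$, and for $t<p$ put
$$q_t=\begin{cases}\min(\lambda/G,\,1/\lambda)&\text{if }t\equiv p\pmod2,\\ 1/\lambda&\text{otherwise.}\end{cases}$$
Let $A_{p+1}$ be $\emptyset$ or $[n]$ with equal probability, so $q_{p+1}=1/2$. Then $q_tq_{t+1}\le1/G$ for all $t\in[p]$. By the definition of $G$,
$$\mathbb E|U|=\frac n{\lambda^b\,G\,\max(G,\lambda^2)^{r-1}}=\min\Big\{\frac n{\lambda^bG^r},\ \frac n{\lambda^{p-1}G}\Big\}\ge\lambda.$$

If $A_{p+1}=\emptyset$, then $\mathrm{opt}\le p+1$. If $A_{p+1}=[n]$, only decoys meet $U$, so $\mathrm{opt}\ge1/(2\beta)>\alpha(p+1)$. An $\alpha$-estimate therefore identifies $A_{p+1}$.

As in Section 5, $\Delta\ge0.15$. Proposition 5 gives $\sigma=\Omega\big(mG(\lambda)/(\alpha p^6)\big)$. ∎

## 7. Matching algorithms

The tools in this section are known: reweighting [C95, IMRUVY17], element sampling [DIMV14, HIMV16, AKL16], and threshold pruning [CW16]. We arrange them so that the pass counts match the lower bounds.

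### 7.1 Proof of Theorem 1(b)

For $j=1$, store the input. For $j\ge2$, put
$$E=\lceil1/\varepsilon\rceil,\qquad T=(j-1)(E+1)+1,\qquad\delta=\frac1{12T^2},\qquad s=\lceil(4n)^{1/j}\rceil.$$
Run the procedure below in parallel for every guess $\kappa\in[1,(1+\delta)n]$ that is a power of $1+\delta$. One guess satisfies $\mathrm{opt}^*\le\kappa\le(1+\delta)\mathrm{opt}^*$.

**Candidates.** Let $Z=\Theta(\Lambda/\delta^2)$ be a sufficiently large integer. Let $\mathcal X$ be the set of nonnegative vectors whose entries are multiples of $1/Z$ and whose sum is at most $(1+3\delta)\kappa$. Then $|\mathcal X|\le(m+1)^{2\kappa Z}$.

If $\kappa\ge\mathrm{opt}^*$, then $\mathcal X$ contains a fractional cover. To see this, scale an optimal solution by $1+\delta$. Round each entry independently to an adjacent multiple of $1/Z$, preserving its mean. By Chernoff bounds, the $n$ covering constraints and the cost bound all hold with positive probability.

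**Iterations.** Give each element weight $1$. For $i=1,\dots,T$, do the following.

1. Sample $h=\lceil sT\log(|\mathcal X|/\eta)\rceil$ elements independently, in proportion to their weights. Here $1/\eta$ is $10T$ times the number of guesses.
2. In one pass, record the sets containing each sampled element. Discard an element once it is seen in more than $m/(\delta\kappa)$ sets.
3. Choose $x\in\mathcal X$ that covers the remaining sampled elements, and abort this guess if there is none. Let $x^{(i)}$ be $x$ with $\delta\kappa/m$ added to every entry. This vector also covers the discarded elements.
4. In a second pass, find the elements that $x^{(i)}$ covers to an extent less than $1$. Multiply their weights by $s$.

Output $\sum_ix^{(i)}/(T-j+1)$ for the smallest guess that did not abort. The last execution of step 4 is needed only in the analysis, so there are $2T-1=p'$ passes. Nothing depends on the order of the incidences.

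**Feasibility.** Suppose a shifted candidate fails on more than a $1/(sT)$ fraction of the weight. It covers the whole sample with probability at most $e^{-h/(sT)}\le\eta/|\mathcal X|$. So with probability at least $0.9$, no such candidate is chosen in any iteration of any guess.

The final total weight is then at most $n(1+1/T)^T<4n\le s^j$. Hence every element fails in at most $j-1$ iterations, and the output is a fractional cover.

**Cost.** The correct guess does not abort. For the chosen guess, each $x^{(i)}$ therefore costs at most $(1+4\delta)\kappa\le(1+6\delta)\mathrm{opt}^*$. Moreover,
$$\frac T{T-j+1}=1+\frac1E-\frac1{E((j-1)E+1)}\le1+\varepsilon-\frac1{T^2}.$$
Multiplying by $1+6\delta$ adds at most $12\delta=1/T^2$. So the cost is at most $(1+\varepsilon)\mathrm{opt}^*$.

**Space.** Step 2 stores $O(hm/(\delta\kappa))=ms\cdot\mathrm{poly}(T,\Lambda)$ incidences per guess. Everything else takes $m\cdot\mathrm{poly}(T,\Lambda)$ bits. ∎

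### 7.2 Proof of Theorem 3(b)

Put $a=\alpha/(6p)\ge1$. Run all guesses $\kappa\in\{1,2,4,\dots\}$ below $2n$ in parallel. The correct guess has $\mathrm{opt}\le\kappa<2\,\mathrm{opt}$.

Each run keeps the uncovered elements, a certificate for the covered ones, and a target bound $u$ on the number uncovered. Initially $u=n$. Given a parameter $g$, there are three kinds of pass.

- **Prune.** Abort if more than $u$ elements are uncovered. Otherwise, take each arriving set that covers at least $u/(a\kappa)$ new elements. This takes at most $a\kappa$ sets. Afterwards every set has fewer than $u/(a\kappa)$ uncovered elements, so for the correct guess at most $u/a$ remain. Replace $u$ by $u/a$.
- **Sample.** Check the bound and take sets as in a prune pass. In addition, mark each element beforehand with probability $\theta=\min(1,5\Lambda\kappa g/u)$. For each set not taken, store its marked uncovered elements. At the end, choose at most $\kappa$ sets that cover the marked elements still uncovered, and abort if this is impossible. Replace $u$ by $u/g$.
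- **Update.** Record what the sets chosen at the end of the preceding pass cover.

Consider a sample pass, with $u$ at its initial value. If $\theta=1$, nothing remains uncovered. If $\theta<1$, note that the pruning is independent of the marks. By a union bound, the chosen sets leave more than $u/g$ elements uncovered with probability at most
$$(m+1)^\kappa e^{-\theta u/g}\le m^{-3}.$$
This holds for every guess.

The expected number of stored incidences is at most $m\theta u/(a\kappa)\le5\Lambda mg/a$. We abort a run that exceeds $100p$ times this bound. With probability at least $0.9$, the correct guess never aborts and all the sampling guarantees hold.

**Finding a cover.** Make $b$ prune passes. Then make $r$ sample passes, separated by $r-1$ update passes. This is $p$ passes in all.

Take $g=F(a)$. Before the last pass, $u=n/(a^bg^{r-1})=g$, so $\theta=1$. Every surviving run thus has a certified cover of size at most $p(a+1)\kappa\le\alpha\kappa/3$. Output the cover of the smallest surviving guess.

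**Estimation.** One option is the same schedule with $g=(n/a^{1+b})^{1/r}$. The other is $p-1$ prune passes followed by one sample pass with $g=n/a^p$. Use the option with the smaller $g$, so that $g=G(a)$.

In either option at most $a$ elements remain uncovered. Every surviving guess therefore satisfies
$$\mathrm{opt}\le p(a+1)\kappa+a\le\alpha\kappa/2.$$
Output $\alpha\kappa/2$ for the smallest surviving guess. This is at most $\alpha\cdot\mathrm{opt}$.

In all cases $g\ge a$, so the space is $\tilde O(mg/a+n)=\tilde O(mg/\alpha)$. Finally, $F(a)\le6p\,F(\alpha)$. ∎

### 7.3 Proof of Corollary 2

Choose $c'$ so that, for $j\le1+\log n$, both overhead factors in Theorem 1 are less than $\Gamma_0=(2\varepsilon^{-1}\log m)^{c'/2}$. Then $\Gamma_0\le\sqrt s$. Apply parts (a) and (b) with
$$j=\Big\lfloor\frac{\log n}{\log(s\Gamma_0)}\Big\rfloor\qquad\text{and}\qquad j=\Big\lceil\frac{\log n}{\log(s/\Gamma_0)}\Big\rceil,$$
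respectively. Both values are $\Theta(\log n/\log s)$. In the stated asymptotic regime, both are $(1+o(1))\log n/\log s$ and tend to infinity. This proves the claims about LPs.

Fractional dominating set is fractional set cover with closed neighborhoods as the sets. So the upper bound applies to edge streams.

For the lower bound, take the instance of Section 5 with $m=n$. Form its element–set incidence graph, and add a hub adjacent to all set vertices. In the low case, giving the hub weight $1$ yields a solution of cost at most $v_{\rm low}+1$. In the high case, every closed neighborhood still has mass at most $1+2\beta$, so the optimum is at least $v_{\rm high}$. By (7), the lower bound carries over to graphs on $2n+1$ vertices. Taking $s=\operatorname{polylog}n$ completes the proof. ∎

## 8. What remains open

Fix $\varepsilon$ and $j$, and let $m=\mathrm{poly}(n)$. For space $mn^\tau$ with $1/(j+1)<\tau<1/j$, Theorem 1 places the pass complexity of the LP between $(2j-1)\lfloor1/\varepsilon\rfloor+1$ and $2j(\lceil1/\varepsilon\rceil+1)+1$. We do not determine the exact integer.

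Our hard instances have large sets. They do not improve the $\Omega(\log(1/\varepsilon))$ pass lower bound for matching.
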